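# $R$-EQUIVALENCE ON GROUPS OF TYPE $E_7$ OVER FIELDS OF COHOMOLOGICAL DIMENSION TWO

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gille has conjectured that $R$-equivalence is trivial on every semisimple simply connected group over a field of cohomological dimension at most two. For isotropic groups this is a case of the Kneser–Tits problem, and it is known. We prove the conjecture in characteristic zero for all groups of type $E_7$, for all spinor groups, and for those groups of types $D_4$, $E_6$, $E_8$ whose Lie algebra acquires a root element over a quadratic extension. No relation between index and exponent of central simple algebras is assumed. As an application we obtain weak approximation for these groups.

## 0. Introduction

Let $k$ be a field of characteristic zero and $G$ a connected linear algebraic group over $k$. An element $g\in G(k)$ is called $R$-trivial if there is a rational map $\mathbb A^1\dashrightarrow G$ over $k$ which takes the value $1$ at $0$ and the value $g$ at $1$. These elements form a normal subgroup $RG(k)$, and the quotient is written $G(k)/R$. It is trivial when the variety $G$ is rational. For $G=\mathrm{SL}_1(A)$ it is the reduced Whitehead group $SK_1(A)$, which is non-trivial in general by Platonov's examples. For an isotropic, absolutely almost simple, simply connected group it is the Whitehead group of the Kneser–Tits problem ([G3], Thm. 7.2).

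Suppose that $\operatorname{cd}(k)\le2$ and that $G$ is semisimple and simply connected. Serre's Conjecture II predicts that $H^1(k,G)$ is trivial. Its companion, due to Gille ([G4], Conj. 9.5.2), predicts that
$$G(k)/R=1.\tag{$*$}$$
One reduces at once to absolutely almost simple groups.

For type $A$, the assertion follows from work of Yanchevskii [Y1], [Y2] and of Chernousov and Merkurjev [CM1]. Groups of type $C$ are rational, and groups of types $F_4$ and $G_2$ are split over such fields. Colliot-Thélène, Gille and Parimala [CGP] proved $(*)$ for all types but $E_8$, under the additional hypothesis that index and exponent agree for $2$-primary and $3$-primary algebras over the finite extensions of $k$. Without this hypothesis, Gille [G3] treated the isotropic groups, apart from the Tits index $E_{7,1}^{66}$. That case was recently settled by Česnavičius [C], with a second proof by Bouthier and Scavia in an appendix.

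An anisotropic group of type $E_7$ over $k$ has a Tits algebra of exponent $2$ and index $8$ [G2], so it is not covered by any of these results. Our main theorem (5.1) establishes $(*)$ for the following absolutely almost simple groups:

a) all groups of type $E_7$;

b) all spinor groups, that is, all groups of type $B$ or of non-trialitarian type $D$;

c) all groups of type $D_4$, $E_6$ or $E_8$ whose Lie algebra contains a root element over $k$ or over a quadratic extension of $k$.

For a trialitarian group the condition in c) means that it is isotropic over an extension of degree at most two. We do not prove the whole conjecture. In characteristic zero, the cases left are the anisotropic groups of trialitarian type $D_4$, of type $E_6$ and of type $E_8$ which fail this condition.

The proof has three ingredients. The first is geometric. Four general root elements generate a subalgebra of type $D_4$, and this allows us to write a general element of a group of type $E_7$ as a product of elements of subgroups of types $D_4$ and $D_6$. The subgroups of type $D_4$ are trialitarian in general, so the primes $2$ and $3$ both intervene.

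The second ingredient deals with the prime $2$. We use norm maps, in the manner of Gille [G1], Merkurjev [M] and Chernousov–Merkurjev [CM2], together with a computation of zero-cycles on varieties of Borel subgroups. That computation rests on a theorem of Izquierdo and Lucchini Arteche [IL].

The third ingredient, and the main point, deals with the prime $3$. Kostant's section gives a torsor on the regular part of the Lie algebra under the commutative group scheme of centralizers (cf. [N]). From its eighth power we obtain an endomorphism of $G(k)/R$ which behaves like the ninth power map. A quadratic extension as in c) forces the kernel of this endomorphism to have exponent two. This argument is valid over any field of characteristic zero. (Power operations on torsors over local and global fields were considered by Borovoi and Reichstein [BR].) We use Conjecture II only in cases where it has long been known.

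Section 1 collects facts about generically trivial torsors. Section 2 contains the computation of zero-cycles, and Section 3 applies it to spinor groups and to cubes in trialitarian groups. The prime $3$ is treated in Section 4. The main theorem is proved in Section 5, and two applications are given in Section 6.

**Notations and conventions**

All fields have characteristic zero. We write $R_{F/k}$ for Weil restriction. A torus is *quasi-trivial* if it is a product of tori $R_{F/k}\mathbb G_m$. A *spinor group* is a group $\mathrm{Spin}(A,\sigma)$, where $A$ is a central simple algebra of degree at least $3$ with an orthogonal involution. We refer to [KMRT] for these groups and for triality.

By a *rational curve* in a $k$-variety $Z$ we mean a $k$-morphism from a dense open subset of $\mathbb A^1$ to $Z$. The Lie algebra of $G$ is $\mathfrak g$, and the adjoint action is written $gx$.

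## 1. Generically trivial torsors

In this section $G$ is a connected reductive group over an arbitrary field $k$.

**(1.1)** If $W$ is open in an affine space and $u\colon W\to G$ is a morphism, then $u(W(k))$ lies in a single $R$-class, since any two points of $W(k)$ lie on a line. As $G$ is unirational, it follows that every $R$-class is Zariski dense. In particular, every class meets $T(k)$ for some maximal $k$-torus $T$.

For a torus $T$, the group $RT(k)$ is generated by the elements $N_{k'/k}(\lambda(a))$, where $k'/k$ is finite, $\lambda$ is a cocharacter of $T$ over $k'$, and $a\in k'^*$ ([CS], Thm. 2). Norms therefore preserve $R$-triviality in tori, and $T(k)/R$ is killed by the degree of any finite splitting field.

**(1.2)** We use two theorems on torsors.

a) Every $G$-torsor on $\mathbb A^1_k$ is constant (Raghunathan–Ramanathan [RR]).

b) A generically trivial $G$-torsor on an open subset of an affine space is trivial on a neighbourhood of any given finite set of points (Fedorov–Panin [FP]).

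**(1.3) Lemma.** *Let $U$ be a dense open subset of an affine space and $\mathcal Q\to U$ a generically trivial right $G$-torsor. There is a $G(k)$-equivariant map*
$$\pi\colon\mathcal Q(k)\to G(k)/R$$
*which is constant on the $k$-points of each rational curve in $\mathcal Q$. It is unique up to left translation.*

*Proof.* Fix a rational section $s_0$. Given $q\in\mathcal Q(k)$, choose by (1.2b) a local section $s$ through $q$, and write $s=s_0u$ with $u\colon U\dashrightarrow G$. Let $\pi(q)$ be the $R$-class of the values of $u$. Two sections through $q$ differ by a rational map to $G$ which takes the value $1$, so $\pi$ is well defined by (1.1). It is equivariant, and it is constant on the $k$-points of any local section.

Near any $k$-point of its domain, a rational curve in $\mathcal Q$ has the form $s(x(t))\,v(t)$, with $s$ a local section and $v$ a rational curve in $G$. So $\pi$ is constant on its $k$-points.

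Any map with the stated properties is constant on the $k$-points of a local section. Since the domains of two local sections have a $k$-point in common, such a map is determined by one of its values. ∎

## 2. Zero-cycles on varieties of Borel subgroups

**(2.1)** For a smooth projective variety $Y$ over a field $E$ put
$$A_0(Y,K_1)=\operatorname{coker}\Bigl(\bigoplus_{\dim y=1}K_2(E(y))\to\bigoplus_{\dim y=0}E(y)^*\Bigr).$$
The complex on the right is covariant for proper morphisms [Ro]. In particular there is a norm map $N\colon A_0(Y,K_1)\to E^*$. This map is bijective if $Y$ is rational ([KM], Appendix RC). It is injective if $Y$ is a conic: by [CM2] its kernel is the group of $R$-classes of a form of $\mathrm{SL}_2$, and such a form is rational.

The theorem of Izquierdo and Lucchini Arteche [IL] says that if $\operatorname{cd}(K)\le q+1$ and $Z$ is a homogeneous space of a connected linear $K$-group, then $K_q^M(K)$ is generated by the norms from the residue fields of the closed points of $Z$. We need the cases $q=1,2$.

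**(2.2) Lemma.** *Assume $\operatorname{cd}(E)\le2$. Let $Y$ be a projective homogeneous variety and $Y'$ a smooth projective variety over $E$. Suppose that the norm map of $Y_{E(x)}$ is injective for every closed point $x$ of $Y'$. Then*
$$A_0(Y\times Y',K_1)\to A_0(Y',K_1)$$
*is bijective.*

*Proof.* A curve in $Y\times Y'$ either lies over a closed point of $Y'$, or corresponds to a closed point $y$ of $Y_{E(w)}$ for a one-dimensional point $w$ of $Y'$. Dividing first by the relations coming from curves of the first kind, we see that our map is induced on the cokernels of the rows of the commutative square
$$\begin{matrix}
\bigoplus_w\bigoplus_yK_2(E(y))&\to&\bigoplus_xA_0(Y_{E(x)},K_1)\\
\downarrow&&\downarrow\\
\bigoplus_wK_2(E(w))&\to&\bigoplus_xE(x)^*.
\end{matrix}$$
We have $\operatorname{cd}E(w)\le3$ and $\operatorname{cd}E(x)\le2$, so both vertical arrows are surjective by [IL]. The right one is injective by assumption. ∎

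**(2.3) Proposition.** *Assume $\operatorname{cd}(E)\le2$, and let $Y$ be the variety of Borel subgroups of a spinor group over $E$. Then $N\colon A_0(Y,K_1)\to E^*$ is injective.*

*Proof.* Let $C$ be a conic over $E$, and suppose the assertion holds over the residue fields of all closed points of $C$. Lemma (2.2), applied to both projections, gives isomorphisms
$$A_0(Y,K_1)\xleftarrow{\sim}A_0(Y\times C,K_1)\xrightarrow{\sim}A_0(C,K_1)$$
compatible with the norms. So the assertion holds over $E$.

Let the group be $\mathrm{Spin}(A,\sigma)$. By Merkurjev's theorem the class of $A$ is a sum of classes of quaternion algebras. We induct on their number, over all finite extensions of $E$ at once, taking for $C$ the conic of one of them. This reduces us to the case where $A$ is split and $\sigma$ is adjoint to a quadratic form $q$. The same induction, applied to the Clifford invariant of $q$ in $\mathrm{Br}(E)$, reduces us to the case where this invariant is trivial.

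Since $I^3E=0$, the anisotropic part of $q$ then has dimension at most two. Hence the group is quasi-split and $Y$ is rational. ∎

**(2.4)** Let $Z\subset\mathbb A^1\times Y\times\mathbb G_m$ be an integral closed curve which is finite over $\mathbb A^1_E$. Its fibres $Z_0$ and $Z_1$ are zero-cycles on $Y\times\mathbb G_m$. The quotient of the group of zero-cycles by the differences $Z_0-Z_1$ is the Suslin homology group $H_0(Y\times\mathbb G_m)$. There is an isomorphism
$$H_0(Y\times\mathbb G_m)\cong CH_0(Y)\oplus A_0(Y,K_1),$$
functorial in the smooth projective variety $Y$, whose first component is induced by the projection. (The second summand is the motivic homology group $H_{-1,-1}(Y)$; see [V] and [HW], ch. 1.) For $Y=\operatorname{Spec}E$ it is given by degree and norm.

For a finite extension $F/E$, a point $y\in Y(F)$ and $a\in F^*$, let $[y,a]$ be the direct image of $\operatorname{Spec}F$ under $(y,a)$. Proposition (2.3) can now be restated.

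**(2.5) Corollary.** *Let $E$ and $Y$ be as in (2.3). If $y_j\in Y(F_j)$ and $a_j\in F_j^*$ satisfy $\prod_jN_{F_j/E}(a_j)=1$, then $\sum_j\bigl([y_j,a_j]-[y_j,1]\bigr)$ vanishes in $H_0(Y\times\mathbb G_m)$.* ∎

## 3. Norm maps

**(3.1)** Let $G$ be a semisimple simply connected group over a field $k$, and $\mu$ a central subgroup. Assume given an exact sequence
$$1\to\mu\to P_1\xrightarrow{\rho}P\to1,$$
where $P_1$ is quasi-trivial and $P=R_{E/k}\mathbb G_m$ for a finite field extension $E/k$. We shall use two instances.

(i) $\mu=\mu_2$, $E=k$, $P_1=P$ and $\rho(x)=x^2$.

(ii) $G$ is trialitarian with cubic field $E$, $\mu$ is its center $\ker(R_{E/k}\mu_2\to\mu_2)$, $P_1=P$ and $\rho(x)=N_{E/k}(x)x^{-2}$.

Put $\widetilde G=(G\times P_1)/\mu$. Then $\widetilde G/P_1=G/\mu$, and $\rho$ induces a surjection $\nu\colon\widetilde G\to P$ with kernel $G$. As a $G$-torsor over $P$, the variety $\widetilde G$ is induced from the $\mu$-torsor $P_1$. The subgroup $RG(k)$ is normal in $\widetilde G(k)$, and congruences below are taken modulo this subgroup.

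Call a finite extension $F/E$ *admissible* if $G_F$ is quasi-split. The next lemma is a case of the norm principle of Gille [G1] and Merkurjev [M]; we include the short proof.

**(3.2) Lemma.** *If $F$ is admissible, then $N_{F/E}\colon R_{F/k}\mathbb G_m\to P$ lifts to a rational map to $\widetilde G$.*

*Proof.* Let $K$ be the function field of $R_{F/k}\mathbb G_m$ and $a\in F\otimes_kK$ the generic element. It generates the field $F\otimes_kK$ over $K$. The element $1+t(a-1)$ is invertible on $\mathbb A^1_K$ outside one closed point, whose residue field is $F\otimes_kK$. Pull back the torsor $\widetilde G$ by the norm of this element.

Over the completion at the missing point, $G$ is quasi-split, so $\mu$ lies in a quasi-trivial maximal torus of $G$. The pulled back torsor is therefore trivial over this completion, and it extends to $\mathbb A^1_K$. It is trivial at $t=0$, hence at $t=1$ by (1.2a). ∎

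**(3.3)** Let $F$ be admissible and $a\in F^*$. By (3.2) and (1.2b) there is a rational lift $\varphi$ of $N_{F/E}$ which is defined at $1$, at $a$ and at any finite number of further points, with $\varphi(1)=1$. Put
$$\theta_F(a)=\varphi(a)\in\widetilde G(k)/RG(k).$$
The quotient of two lifts takes values in $G$, so by (1.1) this class does not depend on $\varphi$. Likewise the rational maps $\varphi(ab)^{-1}\varphi(a)\varphi(b)$ and $[\varphi(a),\gamma]$, for $\gamma\in\widetilde G(k)$, take values in $G$. Hence $\theta_F$ is a homomorphism with central image.

More generally, let $W$ be open in an affine space, let $f_j\colon W\to R_{F_j/k}\mathbb G_m$ be morphisms with $F_j$ admissible, and let $\varphi\colon W\dashrightarrow\widetilde G$ satisfy $\nu\circ\varphi=\prod_jN_{F_j/E}\circ f_j$. If $\varphi$ is defined at $w,w_0\in W(k)$, then
$$\varphi(w)\varphi(w_0)^{-1}\equiv\prod_j\theta_{F_j}\bigl(f_j(w)/f_j(w_0)\bigr).\tag{1}$$
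Indeed, for suitable lifts $\varphi_j$ of the norm maps, $\varphi$ differs from $\prod_j\varphi_j\circ f_j$ by a rational map to $G$ which is defined at $w$ and $w_0$. In particular $\theta_{F'}=\theta_F\circ N_{F'/F}$ for $F'\supset F$.

Let $Y$ be the variety of Borel subgroups of $G_E$. By the last formula, there is a homomorphism $\theta$ on the group of zero-cycles of $Y\times_E\mathbb G_m$ such that $\theta[y,a]=\theta_F(a)$ for $y\in Y(F)$ and $a\in F^*$.

**(3.4) Lemma.** *The homomorphism $\theta$ factors through $H_0(Y\times\mathbb G_m)$.*

*Proof.* Let $Z$ be as in (2.4), let $Z'$ be its normalization, and let $a$ be the unit on $Z'$ given by the projection to $\mathbb G_m$. The curve $Z'$ is finite and flat over $\mathbb A^1_k$. So
$$W=R_{Z'/\mathbb A^1_k}\mathbb G_m$$
is open in an affine space, and the norm from $Z'$ to $\mathbb A^1_E$ gives a morphism $N\colon W\to P$.

The group $G$ is quasi-split over the function field of $Z'$. By Lemma (3.2), applied over the function field of $\mathbb A^1_k$, the map $N$ has a rational lift $\varphi$. The units $1$ and $a$ define sections $s\mapsto1_s$ and $s\mapsto a_s$ of $W\to\mathbb A^1$. We choose $\varphi$ to be defined at $1_0,1_1,a_0,a_1$.

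The map $N$ is constant along both sections, because $E[s]^*=E^*$. Hence $\varphi(1_0)\equiv\varphi(1_1)$ and $\varphi(a_0)\equiv\varphi(a_1)$.

On the fibre of $W$ over $s\in\{0,1\}$ we have
$$N(b)=\prod_zN_{E(z)/E}(b(z))^{e_z},$$
where $z$ runs over the points of $Z'$ above $s$ and $e_z$ is the ramification index. So (1) gives $\varphi(a_s)\varphi(1_s)^{-1}\equiv\theta(Z_s)$. Thus $\theta(Z_0)=\theta(Z_1)$. ∎

**(3.5) Proposition.** *In the situation of (3.1), assume that $\operatorname{cd}(k)\le2$ and that $G_E$ is a spinor group. Let $T$ be a maximal $k$-torus of $G$. If $g\in T(k)$ has $R$-trivial image in $T/\mu$, then $g\in RG(k)$.*

*Proof.* Put $\widetilde T=(T\times P_1)/\mu$. The kernel of $\widetilde T\to T/\mu$ is the quasi-trivial torus $P_1$, which is rational and has only trivial torsors over semilocal rings. So $g$ is $R$-trivial in $\widetilde T$. By (1.1),
$$g=\prod_iN_{k_i/k}(\lambda_i(a_i))$$
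with cocharacters $\lambda_i$ of $\widetilde T$ over finite extensions $k_i$. By [IL], each $a_i$ is a product of norms from extensions of $k_i$ over which $G$ is quasi-split. We may therefore assume that $G$ is quasi-split over every $k_i$.

Consider the homomorphism
$$\varphi=\prod_iN_{k_i/k}\circ\lambda_i\colon\ W=\prod_iR_{k_i/k}\mathbb G_m\to\widetilde G.$$
Any homomorphism $R_{k_i/k}\mathbb G_m\to P$ is a product of powers of the maps $a\mapsto N_{F/E}(a)$, where $F$ runs over the factor fields of $k_i\otimes_kE$. These fields are admissible. Formula (1), with $w=(a_i)$ and $w_0=1$, thus yields $g\equiv\prod_j\theta_{F_j}(b_j)$ for certain admissible $F_j$ and $b_j\in F_j^*$.

We have $\prod_jN_{F_j/E}(b_j)=\nu(g)=1$. By (2.5) and (3.4), $g\equiv1$. ∎

**(3.6) Theorem.** *Assume $\operatorname{cd}(k)\le2$.*

a) *If $G$ is a spinor group, then $G(k)/R=1$.*

b) *If $G$ is simply connected of trialitarian type $D_4$, then $g^3\in RG(k)$ for every $g\in G(k)$.*

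*Proof.* By (1.1) it is enough to consider elements $g$ of a maximal $k$-torus $T$.

a) Use (3.1)(i), with $\mu$ the kernel of $G\to\mathrm{SO}(A,\sigma)$. The torus $T/\mu$ is rational, by the Cayley transform. So (3.5) applies to $g$.

b) Use (3.1)(ii). Over $E$ the group $G$ is a spinor group, and $T_E\to(T/\mu)_E$ factors through a maximal torus of the corresponding special orthogonal group. Hence the image $\bar g$ of $g$ in $T/\mu$ is $R$-trivial over $E$. Its norm $\bar g^3$ is $R$-trivial over $k$, and (3.5) applies to $g^3$. ∎

## 4. Powers of the Kostant torsor

In this section the field $k$ is again arbitrary.

**(4.1)** Let $G$ be absolutely almost simple and simply connected of type $D_4$, $E_6$, $E_7$ or $E_8$. Let $\kappa$ be the Killing form and $\mathcal O\subset\mathfrak g$ the minimal nonzero nilpotent orbit, whose points we call *root elements*. In the four cases $\mathcal O$ has dimension $10$, $22$, $34$, $58$. The quotient $X=\mathcal O/\mathbb G_m$ is a projective homogeneous variety.

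We recall some standard facts over an algebraic closure. The pairs of lines $(\ell,\ell')\in X\times X$ with $\kappa(\ell,\ell')\ne0$ form a single open orbit. The stabilizer of such a pair is a Levi subgroup $M$, which acts on $\ell$ and $\ell'$ by opposite roots $\alpha$ and $-\alpha$. The roots of $M$ are those orthogonal to $\alpha$.

The highest root being a fundamental weight, $\alpha$ generates the character group of $M$. So its kernel is the derived group of $M$. This group is simply connected, of type $3A_1$, $A_5$, $D_6$, $E_7$ respectively.

Consider the condition

(Q) $\quad\mathcal O(L)\ne\emptyset$ for some quadratic étale $k$-algebra $L$.

It is equivalent to $X(L)\ne\emptyset$, and it implies that $X_L$ and $\mathcal O_L$ are rational over $L$.

**(4.2) Theorem.** *Let $G$ be simply connected of type $D_4$ over $k$, and assume* (Q). *Then $g^{256}\in RG(k)$ for every $g\in G(k)$.*

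**(4.3)** Let $U\subset\mathfrak g$ be the open set of regular elements and $I\subset U\times G$ the group scheme of centralizers. Let $\mu$ be the center of $G$; it has exponent two. Let $G_0$ be the quasi-split inner form of $G$, let $\Sigma\subset\mathfrak g_0$ be a Kostant slice defined over $k$, and let $\mathcal E$ be the torsor of inner twistings $G_0\to G$.

By Kostant's results ([K]; see also [N], §§1.2 and 2.1), the complement of $U$ has codimension at least two, $I$ is smooth and commutative over $U$, and
$$\mathcal P=\mathcal E\times\Sigma\to U,\qquad(\phi,s)\mapsto\phi(s),$$
is a torsor under $I/\mu$. The group $G$ acts on $\mathcal P$ through $\mathcal E$, compatibly with its action on $U$. The torsor structure is the restriction of this action to the centralizers.

Let $\mathcal T\to U$ be the $I$-torsor induced from $\mathcal P$ by the homomorphism
$$I/\mu\to I,\qquad i\mapsto i^8.$$
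We write the action of $I$ on the right. The group $G$ acts on $\mathcal T$, and
$$g(\tau i)=(g\tau)(gig^{-1}),\qquad g\tau=\tau g^8\quad\text{if }\tau\in\mathcal T_x,\ g\in I_x.\tag{2}$$

Let $\mathcal Q=\mathcal T\times^IG$ be the induced right $G$-torsor on $U$. Its points are written $[\tau,\gamma]$, with $[\tau i,\gamma]=[\tau,i\gamma]$. By (2), the formula $g[\tau,\gamma]=[g\tau,g\gamma]$ defines a left action of $G$ on $\mathcal Q$. It commutes with the right action, and
$$g[\tau,\gamma]=[\tau g^9,\gamma]\quad\text{if }\tau\in\mathcal T_x,\ g\in I_x.\tag{3}$$

Now fix $L$ as in (Q). The variety $R_{L/k}X_L$ is a rational $k$-form of $X\times X$. Over its open $G$-orbit, the Lie algebras of the stabilizers $M$ form a vector bundle. Let $V$ be the dense open subset of this bundle consisting of the elements which are regular semisimple in $\mathfrak g$. Then $V$ is a $k$-rational $G$-variety, and there is a $G$-equivariant map $p\colon V\to U$.

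**(4.4) Lemma.** *Let $A$ be a semilocal domain containing $k$, and let $x\in p(V(A))$. Then the torsor $\mathcal T_x$ is trivial. If $A=k$, the square of every element of $I_x(k)$ is $R$-trivial.*

*Proof.* The group $T=I_x$ is a maximal torus of the corresponding $A$-group $M$. The six roots of $M$, together with $\pm\alpha$, form four mutually orthogonal pairs $\pm\alpha_1,\dots,\pm\alpha_4$. This set is Galois stable. It defines a quartic étale $A$-algebra $A'$ and a quadratic étale $A'$-algebra $A''$.

The lattice spanned by the $\alpha_j^\vee$ is the cocharacter lattice of the torus
$$S=\ker\bigl(N\colon R_{A''/A}\mathbb G_m\to R_{A'/A}\mathbb G_m\bigr).$$
For every cocharacter $\lambda$ of $T/\mu$ we have $2\lambda=\sum_j\langle\alpha_j,\lambda\rangle\alpha_j^\vee$. So the squaring map $T/\mu\to T$ factors through $S$.

The group $H^1(A,S)=A'^*/N(A''^*)$ is killed by $2$. Hence the eighth power map $T/\mu\to T$ is zero on $H^1(A,-)$, which gives the first assertion. If $A=k$, the torus $S$ is rational, which gives the second. ∎

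**(4.5)** *Proof of Theorem* (4.2). We first show that $\mathcal Q$ is generically trivial. Choose $x_0\in p(V(k))$. Since $\mathfrak g\setminus U$ has codimension at least two, the affine line joining $x_0$ to the generic point of $\mathfrak g$ lies in $U$. The restriction of $\mathcal Q$ to this line is constant by (1.2a), and its fibre at $x_0$ is trivial by (4.4). This proves the claim.

Let $\pi$ be as in Lemma (1.3). For $g\in G(k)$, the map $q\mapsto\pi(gq)$ has the same properties as $\pi$. By uniqueness there is a homomorphism
$$\psi\colon G(k)\to G(k)/R\qquad\text{with}\qquad\pi(gq)=\psi(g)\pi(q).$$

*If $g$ lies in a maximal $k$-torus $T$, then $\psi(g^{128})=1$.* The Galois group of the minimal splitting field of $T$ embeds in the automorphism group of the root system $D_4$, which has order $1152=9\cdot128$. So by (1.1), $g^{1152}$ is joined to $1$ by a rational curve in $T$.

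Choose $x\in U(k)$ with $I_x=T$. By (1.2b) there is a point $q\in\mathcal Q_x(k)$. The torus $T$ acts on $\mathcal Q_x$ over $k$ by $t*[\tau,\gamma]=[\tau t,\gamma]$, and (3) says that $g^{128}q=g^{1152}*q$. This point is joined to $q$ by a rational curve. Thus $\pi(g^{128}q)=\pi(q)$.

*If $h\in G(k)$ and $\psi(h)=1$, then $h^2\in RG(k)$.* Let $V'$ be a dense open subset of $V$ which is isomorphic to an open subset of an affine space, and choose $v\in V'(k)$ with $hv\in V'(k)$. There is a rational curve in $V$ with values $v$ at $0$ and $hv$ at $1$.

Apply Lemma (4.4) to the semilocal ring of $\mathbb A^1$ at $\{0,1\}$. It shows that the image of this curve in $U$ lifts to a rational curve $\tau(t)$ in $\mathcal T$, defined at $0$ and $1$. The points $\tau(1)$ and $h\tau(0)$ both lie over $p(hv)$, so
$$\tau(1)=(h\tau(0))\,i\qquad\text{for some } i\in I_{p(hv)}(k).$$
Put $q=[\tau(0),1]$. Then $[\tau(1),1]=[h\tau(0),i]=(hq)\cdot h^{-1}i$, and therefore
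$$\pi(q)=\pi[\tau(1),1]=\psi(h)\,\pi(q)\,h^{-1}i=\pi(q)\,h^{-1}i.$$
Thus $h$ and $i$ are $R$-equivalent. By (4.4), $i^2$ is $R$-trivial, and hence so is $h^2$.

Taking $h=g^{128}$ we obtain the theorem for elements of maximal $k$-tori. These represent all $R$-classes by (1.1). ∎

**(4.6) Corollary.** *If $\operatorname{cd}(k)\le2$ and $G$ is a simply connected group of type $D_4$ which satisfies* (Q), *then $G(k)/R=1$.*

*Proof.* If $G$ is not trialitarian, use (3.6a). Otherwise the order of each element of $G(k)/R$ divides both $3$ and $256$, by (3.6b) and (4.2). ∎

## 5. The main theorem

**(5.1) Theorem.** *Let $k$ be a field of characteristic zero with $\operatorname{cd}(k)\le2$, and let $G$ be an absolutely almost simple, simply connected $k$-group. Then $G(k)/R=1$ in each of the following cases:*

a) *$G$ is of type $E_7$;*

b) *$G$ is a spinor group;*

c) *$G$ is of type $D_4$, $E_6$ or $E_8$ and satisfies* (Q).

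The proof rests on a reduction to smaller groups. Let $G$ be of type $E_6$, $E_7$ or $E_8$. Over an algebraic closure, let $D_0$ be the derived group of a Levi subgroup of type $D_4$. It is simply connected. Call a quadruple in $\mathcal O^4$ *general* if it generates the Lie algebra of a conjugate of $D_0$ and consists of root elements of that Lie algebra.

**(5.2) Lemma.** *The general quadruples contain a dense open subset of $\mathcal O^4$ which is stable under rescaling of the four entries.*

*Proof.* Let $\mathcal O_0\subset\mathcal O$ be the variety of root elements of $D_0$. A simple Lie algebra of type $D_4$ is generated by four root elements [CSUW]. So the generating quadruples form a dense open subset $\Omega$ of $\mathcal O_0^4$, of dimension $40$.

Let $N$ be the normalizer of $D_0$. The map $G\times^N\Omega\to\mathcal O^4$ is injective, because a quadruple determines the subalgebra which it generates. Its image is the set of general quadruples.

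The connected centralizer of $D_0$ is a two-dimensional torus, a group of type $3A_1$, or a group of type $D_4$, according to the type of $G$. So $\dim N=30,37,56$, and the source has dimension
$$78-30+40=88,\qquad133-37+40=136,\qquad248-56+40=232.$$
In each case this is $4\dim\mathcal O$, so the map is dominant. The interior of its image has the required properties. ∎

**(5.3) Proposition.** *Assume that $\operatorname{cd}(k)\le2$ and that $G$ is of type $E_6$, $E_7$ or $E_8$ and satisfies* (Q). *Then $G$ has a simply connected $k$-subgroup $H$, of type $A_5$, $D_6$ or $E_7$ respectively, such that $H(k)/R\to G(k)/R$ is surjective.*

*Proof.* Let $L$ be as in (Q), and denote the conjugation of $L/k$ by a bar. Since $R_{L/k}\mathcal O_L$ is rational, there is $e\in\mathcal O(L)$ with $c=\kappa(e,\bar e)\ne0$. By symmetry of $\kappa$ we have $c\in k^*$.

Let $Z\subset R_{L/k}\mathcal O_L$ be the $k$-variety defined by $\kappa(z,\bar z)=c$. Geometrically it consists of the pairs of root elements with scalar product $c$. By (4.1) it is a homogeneous $G$-space, and the stabilizer $H$ of $e$ is simply connected of the stated type.

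Any pair of root elements with nonzero scalar product can be rescaled to lie in $Z$. Lemma (5.2) therefore shows that the quadruple $(e,\bar e,ge,g\bar e)$ is general for all $g$ in a dense open subset of $G$. By (1.1), every $R$-class contains such an element $g\in G(k)$.

The subalgebra of $\mathfrak g\otimes_kL$ generated by this quadruple is stable under conjugation. So it comes from a simply connected $k$-subgroup $D\subset G$ of type $D_4$. The group $D$ satisfies (Q), since its Lie algebra contains $e$ over $L$.

Both $e$ and $ge$ are $k$-points of the subvariety $Z_D\subset Z$ formed by the root elements of $D$. The restriction of $\kappa$ to the Lie algebra of $D$ is a nonzero multiple of its Killing form. Hence by (4.1), $Z_D$ is a homogeneous $D$-space, and the stabilizer $H_D$ of $e$ is simply connected of type $3A_1$.

Such a group is a product of Weil restrictions of groups $\mathrm{SL}_1(B)$, with $B$ a quaternion algebra. Reduced norms are surjective over the finite extensions of $k$, so $H^1(k,H_D)=1$. Consequently $ge=de$ for some $d\in D(k)$. Then $g\in dH(k)$, and $d$ is $R$-trivial by Corollary (4.6). ∎

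**(5.4)** *Proof of Theorem* (5.1). Assertion b) is (3.6a).

Let $G$ be of type $E_7$. Its Tits algebra has exponent at most $2$ and index dividing $8$. A division algebra of degree $8$ and exponent $2$ has a quadratic subfield, by Rowen's theorem [Rw]. So there is a quadratic étale algebra $L$ over which the index divides $4$.

Over a field of cohomological dimension at most two, a group of type $E_7$ whose Tits algebra has index $1$, $2$ or $4$ is split or has Tits index $E_{7,4}^9$ or $E_{7,1}^{66}$ (Gille [G2]; see also [G4], ch. 8). In each of these indices the vertex attached to the highest root is distinguished. Thus $X(L)\ne\emptyset$, and (Q) holds. Now a) follows from (5.3) and from b), applied to a group of type $D_6$.

For type $D_4$, assertion c) is (4.6). For type $E_8$ it follows from (5.3) and a). For type $E_6$ it follows from (5.3) and the known case of type $A$ ([Y1], [Y2], [CM1]). ∎

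**(5.5) Remark.** If $G$ is isotropic of type $E_7$, one may take $L=k\times k$. So we recover, in characteristic zero, the theorem of [C] on the index $E_{7,1}^{66}$, which was not used above. For a trialitarian group which does not satisfy (Q), we obtain only that $G(k)/R$ has exponent dividing $3$.

## 6. Applications

We keep the assumption $\operatorname{cd}(k)\le2$.

**(6.1) Corollary.** *Every adjoint group of type $E_7$ over $k$ has trivial $R$-equivalence.*

*Proof.* Write the group as $G/\mu$ with $G$ simply connected, and use (3.1)(i). The map $\widetilde G(k)\to(G/\mu)(k)$ is surjective by Hilbert's Theorem 90.

Let $\gamma\in\widetilde G(k)$. By [IL], $\nu(\gamma)$ is a product of norms from admissible fields. The values of the maps $\theta_F$ are represented by $R$-trivial elements of $\widetilde G(k)$, by construction. Hence $\gamma\in R\widetilde G(k)\cdot G(k)$, and Theorem (5.1) shows that $\gamma$ is $R$-trivial. ∎

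**(6.2) Corollary.** *Let $G$ be as in Theorem (5.1), and let $S$ be a finite set of pairwise inequivalent non-trivial valuations of rank one on $k$. Then $G(k)$ is dense in $\prod_{v\in S}G(k_v)$.*

*Proof.* Sawant has shown that $RG(k)$ is dense in $\prod_{v\in S}RG(k_v)$ for every absolutely almost simple, simply connected group over an infinite field ([Sa], Thm. 5.1).

The absolute Galois group of the completion $k_v$ is a closed subgroup of that of $k$, so $\operatorname{cd}(k_v)\le2$. The hypotheses on $G$ are preserved by extension of the base field. Hence $RG(k_v)=G(k_v)$ by Theorem (5.1). ∎
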